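\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amsmath,amstext,amsthm,amssymb}
\usepackage[width=6.4in,height=8.5in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ini}{in}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[A Bombieri theorem in arbitrary bidimension]{A Bombieri theorem for Lelong numbers of currents of arbitrary bidimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a positive closed current of bidimension $(p,p)$ on $\PP^n$, $0<p<n$. We prove that the points where the Lelong number of $T$ is at least $\alpha$ lie on an algebraic set of pure dimension $p$ and degree at most $(n+3)!\,\|T\|/\alpha$. The linear dependence on $\|T\|/\alpha$ is optimal. For $p=n-1$ a bound of this form is a classical theorem of Bombieri. We show that, up to a factor depending only on $n$, the least degree of a $p$-dimensional variety through a finite set equals the least mass of a current with Lelong numbers at least $1$ on the set, and also a colength that can be computed by linear algebra. On multiprojective spaces we obtain the linear bound with a constant independent of the K\"ahler class.
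\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:intro}

Given a positive closed current $T$ of bidimension $(p,p)$ on a complex manifold $M$ and a number $\alpha>0$, put
\[E_\alpha(T):=\{x\in M:\,\nu(T,x)\geq\alpha\}\,,\]
where $\nu(T,x)$ denotes the Lelong number. By Siu's theorem \cite{Siu74} this set is analytic and its components have dimension at most $p$. On $M=\PP^n$, with Fubini--Study form $\omega$, the size of $T$ is measured by its mass $\|T\|=\int T\wedge\omega^p$. The basic quantitative question is to find the least degree of a $p$-dimensional variety containing $E_\alpha(T)$, in terms of $\|T\|/\alpha$.

When $\alpha$ is comparable to $\|T\|$ there are precise answers involving linear spaces and conics \cite{C06,CG09,CT15,He19}. For instance, Coman and Truong \cite{CT15} showed that $E_\alpha(T)$ lies in a $p$-plane if $\alpha>\frac{p+1}{p+2}\|T\|$. Coman and Heffers \cite{CH20} proved theorems of this kind for currents of bidegree $(1,1)$ on products of projective spaces. For small $\alpha$ the answer is known when $p=n-1$. Bombieri's theorem \cite{B70}, as sharpened by Skoda \cite{Sk77}, places $E_\alpha(T)$ on a hypersurface of degree at most $n\|T\|/\alpha$. This is the origin of the theory of Waldschmidt constants \cite{Wa77}, where the conjectures of Chudnovsky and Demailly were recently proved by H\`a and Sivakumar \cite{HS26}. See also \cite{KY26} for currents on $\PP^2$.

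Bombieri's proof applies $L^2$ estimates to a plurisubharmonic (psh) potential of $T$, and there is no such potential when $p<n-1$. The bounds available in that case are, to our knowledge, all nonlinear. Projecting to $\PP^{p+1}$ in several directions and intersecting the resulting cones gives a degree of order $(\|T\|/\alpha)^{n-p}$. The induction in \cite[Theorem 3.4]{CT15}, which works on every compact K\"ahler manifold, gives the order $(\|T\|/\alpha)^{2^p}$. The inequalities of \cite{D92,Me98,DV23} estimate components of upper level sets. Covering the components one at a time cannot give a linear bound, since $E_\alpha(T)$ may consist of about $(\|T\|/\alpha)^{p+1}$ isolated points (Example \ref{E:linear}).

Our goal is to prove the linear bound in every bidimension. Throughout the paper
\[0<p<n\,,\qquad q:=n-p\,.\]
A \emph{$p$-variety} is an algebraic set, possibly reducible or empty, all of whose irreducible components have dimension $p$. Its degree is the sum of the degrees of its components.

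\begin{Theorem}\label{T:main}
Let $T$ be a positive closed current of bidimension $(p,p)$ on $\PP^n$. For every $\alpha>0$ there is a $p$-variety $W\subset\PP^n$ such that
\[E_\alpha(T)\subset W\,,\qquad \deg W\leq (n+3)!\;\frac{\|T\|}{\alpha}\,.\]
\end{Theorem}

Theorem \ref{T:main} follows from a comparison of three invariants of a nonempty finite set $Z\subset\PP^n$. Let $R$ be the homogeneous coordinate ring of $\PP^n$ and $I_Z\subset R$ the ideal of $Z$. We define
\[\begin{split}
\delta_p(Z)&:=\min\{\deg W:\,W\text{ is a $p$-variety, }Z\subset W\}\,,\\
m_p(Z)&:=\inf\{\|T\|:\,T\text{ is positive closed of bidimension $(p,p)$, }Z\subset E_1(T)\}\,,\\
\mu_p(Z)&:=\dim_\CC R/(I_Z+(w_0,\ldots,w_p))\,,
\end{split}\]
where $w_0,\ldots,w_p$ are generic linear forms. If $p=n-1$, then $\delta_p(Z)=\mu_p(Z)$ is the least degree of a form in $I_Z$, and $m_p(Z)$ is the analytic version of the Waldschmidt constant.

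\begin{Theorem}\label{T:three}
For every nonempty finite set $Z\subset\PP^n$ we have
\[m_p(Z)\leq\delta_p(Z)\leq q!\,\mu_p(Z)\leq q\,(13+5\log n)\,n!\;m_p(Z)\leq(n+3)!\;m_p(Z)\,.\]
\end{Theorem}

We next turn to the multiprojective space
\begin{equation}\label{e:X}
X=\PP^{n_1}\times\ldots\times\PP^{n_k}\,,\qquad n=n_1+\ldots+n_k\,.
\end{equation}
Let $\omega_j$ be the pull-back to $X$ of the Fubini--Study form of the $j$-th factor. For $a\in(0,+\infty)^k$ set $\omega_a=a_1\omega_1+\ldots+a_k\omega_k$. The constant in the following theorem is the same for all these K\"ahler classes.

\begin{Theorem}\label{T:multi}
Let $T$ be a positive closed current of bidimension $(p,p)$ on $X$, and let $\alpha>0$.

(i) For every $a\in(0,+\infty)^k$ there is a $p$-variety $W\subset X$ containing $E_\alpha(T)$ such that
\[\int_W\omega_a^p\leq\frac{k^p\,(n+3)!}{\alpha}\int_XT\wedge\omega_a^p\,.\]

(ii) If $p=1$, then $E_\alpha(T)$ lies on a curve $W$ such that
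\[\int_W\omega_j\leq\frac{k^2\,(n+3)!}{\alpha}\int_XT\wedge\omega_j\quad\text{for all }1\leq j\leq k\,.\]
\end{Theorem}

We record three consequences. The first two are purely algebraic, and seem to be new already for curves in $\PP^3$.

\begin{Corollary}\label{C:cons}
(i) If $V$ is an effective $p$-cycle in $\PP^n$ and $m\geq1$, then the points where $V$ has multiplicity at least $m$ lie on a $p$-variety of degree at most $(n+3)!\,(\deg V)/m$.

(ii) For every nonempty finite set $Z\subset\PP^n$ there are weights $\lambda_x\geq0$, $x\in Z$, such that
\[\sum_{x\in Z}\lambda_x\geq\frac{\delta_p(Z)}{(n+3)!}\,,\qquad\sum_{x\in Z}\lambda_x\mult_xV\leq\deg V\ \text{ for every $p$-variety }V\,.\]

(iii) Let $L$ be a very ample line bundle on a projective manifold $M$ of dimension $n$, and let $T$ be a positive closed current of bidimension $(p,p)$ on $M$. For every $\alpha>0$, the set $E_\alpha(T)$ lies on a $p$-variety $W\subset M$ with
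\[L^p\cdot W\leq\frac{(n+3)!\,L^n}{\alpha}\int_MT\wedge c_1(L)^p\,.\]
\end{Corollary}

For $p=1$, the condition on the weights in $(ii)$ says that the class $H-\sum\lambda_xE_x$ is nef on the blow-up of $\PP^n$ along $Z$. Any such class forces $\delta_1(Z)\geq\sum\lambda_x$. Thus, up to a constant, nef classes are the only obstruction to passing a curve of low degree through a finite set.

\smallskip

The main step is the bound for $\mu_p(Z)$ in Theorem \ref{T:three}. If $Z\subset E_1(T)$, then intersecting $T$ with hypersurfaces of degree $s+1$ shows that the Hilbert function of $Z$ is at most $(s+1)^p\|T\|$ in degree $s$. This controls the contribution to $\mu_p(Z)$ of one dyadic range of degrees, but the number of ranges is unbounded. To sum over them we split $Z$ by means of the base locus of the forms of a given degree in $I_Z$. Away from the components of dimension at least $p$ of this locus, we estimate the Hilbert function by pieces of $T$ whose contributions are summable over all degrees. On those components we prove an upper bound, in terms of the generic initial ideal of $I_Z$, with an exact leading coefficient. This term cancels against a lower bound for the Hilbert function, and what remains dominates $\mu_p(Z)$.

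Several ingredients have earlier sources. Bounding Lelong numbers by psh functions with isolated poles is the method of \cite{C06,CG09}, and gluing potentials by a maximum is used in \cite{D92}. Proposition \ref{P:alg} refines Chardin's bound for Hilbert functions \cite{Ch89}. The way we read a generic initial ideal is modeled on the treatment of space curves in \cite{Gr98}. The closest algebraic result we know is the converse of B\'ezout's inequality due to Chardin--Philippon \cite{CP99} and Walsh \cite{W20}: an irreducible variety $V$ of codimension $q$ is a component of the zero set of $q$ polynomials whose degrees have product at most $C_n\deg V$. It concerns one irreducible variety and takes no account of multiplicities, and we do not use it.

\medskip

Section \ref{S:prelim} collects the facts we need about currents and initial ideals. The estimates for Hilbert functions are in Section \ref{S:hilbert}. In Section \ref{S:proofs} we prove Theorems \ref{T:main} and \ref{T:three} and Corollary \ref{C:cons}, and we discuss their sharpness. Theorem \ref{T:multi} is proved in Section \ref{S:multi}.

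\section{Preliminaries}\label{S:prelim}

We use $d^c=\frac{1}{2\pi i}(\partial-\overline\partial)$ and the normalization $\int_{\PP^n}\omega^n=1$. Thus $\|[V]\|=\deg V$ and $\nu([V],x)=\mult_xV$ for a $p$-variety $V\subset\PP^n$. A function $\psi$ is $j\omega$-psh if it is locally the sum of a psh function and a smooth function, and $j\omega+dd^c\psi\geq0$. Let $T$ be a positive closed current of bidimension $(p,p)$ on $\PP^n$. The following facts can be found in \cite{D93} and \cite[Chapter III]{Dbook}.

\smallskip

(C1) Let $B$ be an algebraic set. A positive closed current of finite mass on $\PP^n\setminus B$ extends by zero to a closed current on $\PP^n$ (Skoda--El Mir). In particular $\one_BT$ is positive and closed. If $\dim B<p$ then $\one_BT=0$.

\smallskip

(C2) If $\psi$ is $j\omega$-psh and locally bounded outside a finite set, then $T'=T\wedge(j\omega+dd^c\psi)$ is a positive closed current of bidimension $(p-1,p-1)$ and mass $j\|T\|$. If $\psi\leq\log\dist(\cdot,x)+O(1)$ near $x$, then $\nu(T',x)\geq\nu(T,x)$. In bidimension $(0,0)$ the Lelong number at $x$ is the mass of $\{x\}$.

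\smallskip

(C3) Lelong numbers are invariant under local biholomorphisms, and upper semicontinuous under weak convergence. If $\pi$ is a finite holomorphic map between compact manifolds, then $\nu(\pi_\star S,\pi(x))\geq\nu(S,x)$ for every positive closed current $S$.

\smallskip

The next lemma reduces our theorems to finite sets.

\begin{Lemma}\label{L:finite}
Let $\Omega$ be a K\"ahler form on a projective manifold $M$, let $E\subset M$ and $c\geq0$. Assume that for every $\varepsilon>0$, each finite subset of $E$ lies on a $p$-variety $W$ with $\int_W\Omega^p\leq c+\varepsilon$. Then $E$ lies on a $p$-variety $W$ with $\int_W\Omega^p\leq c$.
\end{Lemma}

\begin{proof}
We may assume that $E\neq\emptyset$. Let $(x_i)$ be a dense sequence in $E$, and choose $W_i\supset\{x_1,\ldots,x_i\}$ with $\int_{W_i}\Omega^p\leq c+1/i$. By Bishop's compactness theorem (see \cite[\S\S15--16]{Chi89}), a subsequence of $[W_i]$ converges to an effective $p$-cycle with integer coefficients and mass at most $c$. By (C3) its support $W$ contains every $x_i$, hence it contains $E$.
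\end{proof}

For $A\subset\PP^n$ we denote by $I_A$ its homogeneous ideal and by $h_A(s)=\dim(R/I_A)_s$ its Hilbert function. We have $h_{A\cup A'}\leq h_A+h_{A'}$. For given $s$, every set $A$ has a finite subset $A_0$ with $|A_0|=h_{A_0}(s)=h_A(s)$.

Fix a nonempty finite set $Z\subset\PP^n$ and write $I=I_Z$. We name the homogeneous coordinates
\[z_1>\ldots>z_q>w_0>w_1>\ldots>w_p\]
and use the degree reverse lexicographic order. By Galligo's theorem there is a monomial ideal $\mathcal G$ such that $\ini(I)=\mathcal G$ for all coordinate systems in a nonempty Zariski open subset of $GL_{n+1}(\CC)$. We call these coordinate systems \emph{generic}. The monomials outside $\mathcal G$ are called \emph{standard}, and there are $h_Z(s)$ of them in degree $s$. We need two properties of $\mathcal G$ (see \cite[\S\S15.7, 15.9]{Ei95}).

\smallskip

(G1) A standard monomial stays standard if one of its factors is replaced by a smaller variable.

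\smallskip

(G2) In generic coordinates, $\ini(I+(w_i,\ldots,w_p))=\mathcal G+(w_i,\ldots,w_p)$ for $0\leq i\leq p$.

\smallskip

For $\beta\in\NN^q$, where $\NN=\{0,1,\ldots\}$, set
\[d(\beta):=\min\{|\beta|+i:\,i\in\NN,\ z^\beta w_0^i\in\mathcal G\}\,,\qquad\Delta:=\{\beta\in\NN^q:\,z^\beta\notin\mathcal G\}\,.\]
Since $p\geq1$, a generic subspace $\{w_1=\ldots=w_p=0\}$ misses $Z$. By (G2), $\mathcal G$ contains a power of each of $z_1,\ldots,z_q,w_0$. So $d(\beta)$ and $\Delta$ are finite. Note that $\beta\in\Delta$ if and only if $d(\beta)>|\beta|$. For $0\leq b\leq s$ let
\[N(b,s):=\#\{\beta\in\NN^q:\,|\beta|=b,\ d(\beta)>s\}\,.\]
All the multi-indices counted here belong to $\Delta$. By (G2) with $i=0$,
\begin{equation}\label{e:mu}
\mu_p(Z)=|\Delta|=\sum_{s\geq0}N(s,s)\,.
\end{equation}

\begin{Lemma}\label{L:count}
For all integers $0\leq b\leq s$ the following hold:

\smallskip

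(i) $\displaystyle h_Z(s)\geq\sum_{\beta:\;|\beta|\leq s<d(\beta)}\binom{s-|\beta|+p}{p}$.

\smallskip

(ii) $\displaystyle N(b,s)\binom{s+q-1}{q-1}\geq N(s,s)\binom{b+q-1}{q-1}$.
\end{Lemma}

\begin{proof}
$(i)$ If $|\beta|\leq s<d(\beta)$, then $z^\beta w_0^{s-|\beta|}$ is standard. By (G1), so is the product of $z^\beta$ with any of the $\binom{s-|\beta|+p}{p}$ monomials of degree $s-|\beta|$ in $w_0,\ldots,w_p$.

$(ii)$ This is the usual double counting of shadows. Let $\gamma\in\Delta$ with $|\gamma|=s$, and let $\beta\leq\gamma$ coordinatewise, with $|\beta|=b$. By (G1), $z^\beta w_0^{s-b}$ is standard, so $d(\beta)>s$. Give the pair $(\gamma,\beta)$ the weight $\prod_i\binom{\gamma_i}{\beta_i}$. For fixed $\gamma$ these weights add up to $\binom sb$. For fixed $\beta$, their sum over all $\gamma\in\NN^q$ with $|\gamma|=s$ is the coefficient of $t^s$ in $t^b(1-t)^{-b-q}$, which is $\binom{s+q-1}{b+q-1}$. Therefore $N(s,s)\binom sb\leq N(b,s)\binom{s+q-1}{b+q-1}$, and this is equivalent to $(ii)$.
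\end{proof}

\section{Estimates for Hilbert functions}\label{S:hilbert}

We begin with a bound for the Lelong numbers at points that impose independent conditions on forms. It improves when the current is not carried by the common zeros of some forms of lower degree.

\begin{Lemma}\label{L:an}
Let $A\subset\PP^n$ be a nonempty finite set with $h_A(s)=|A|$. Let $f_1,\ldots,f_l$ be nonzero forms of degree $r$ vanishing on $A$, and let $B$ be their common zero set. If $T$ is a positive closed current of bidimension $(p,p)$ with $\one_BT=0$, then
\[\sum_{x\in A}\nu(T,x)\leq\min\{r,s+1\}\,(s+1)^{p-1}\|T\|\,.\]
\end{Lemma}

\begin{proof}
Set $j=s+1$. We first check that the forms of degree $j$ in $I_A$ have no common zero $y\notin A$. Work in an affine chart containing $A\cup\{y\}$. For $x\in A$, let $P_x$ be a polynomial of degree at most $s$ equal to $1$ at $x$ and to $0$ on $A\setminus\{x\}$. If $P_x(y)\neq0$ for some $x$, multiply $P_x$ by an affine function that vanishes at $x$ but not at $y$. Otherwise take $1-\sum_xP_x$. In both cases we get a polynomial of degree at most $j$ that vanishes on $A$ but not at $y$.

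Let $(g_i)$ be a basis of $(I_A)_j$. Using the pointwise Fubini--Study norms of forms, define
\[u=\frac12\log\sum_i|f_i|_{FS}^2\,,\qquad v=\frac12\log\sum_i|g_i|_{FS}^2\,.\]
The function $u$ is $r\omega$-psh and smooth off $B$, and $v$ is $j\omega$-psh and smooth off $A$. Both are at most $\log\dist(\cdot,x)+O(1)$ near each $x\in A$. By (C2), the current
\[S=T\wedge(j\omega+dd^cv)^{p-1}\]
has bidimension $(1,1)$ and mass $j^{p-1}\|T\|$, and $\nu(S,x)\geq\nu(T,x)$ for $x\in A$. Wedging once more with $j\omega+dd^cv$ gives $\sum_{x\in A}\nu(T,x)\leq j\|S\|$. This proves the lemma when $r\geq j$.

Assume that $r<j$. Off $A$ the current $S$ is the product of $T$ with a smooth form, and $\one_AS=0$ by (C1). Hence $\one_BS=0$. Let $F\subset\PP^n\setminus B$ be compact, so that $F\cap A=\emptyset$. For a large constant $C$, the function $\psi=\max\{u,v-C\}$ equals $u$ near $F$. It is $j\omega$-psh, locally bounded off $A$, and at most $\log\dist(\cdot,x)+O(1)$ near each $x\in A$. The positive measure $S\wedge(j\omega+dd^c\psi)$ has total mass $j\|S\|$, it has mass at least $\nu(T,x)$ at each $x\in A$, and it dominates $(j-r)\,S\wedge\omega$ on $F$. Thus
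\[j\|S\|\geq\sum_{x\in A}\nu(T,x)+(j-r)\int_FS\wedge\omega\,.\]
Letting $F$ exhaust $\PP^n\setminus B$ we obtain $\sum_{x\in A}\nu(T,x)\leq r\|S\|$.
\end{proof}

We return to the finite set $Z$ and its ideal $I$. For $t\geq0$ let $B_t$ be the common zero set of the forms in $I_t$. These sets decrease from $B_0=\PP^n$, and $B_t=Z$ for large $t$. Let
\[Y_t:=\text{the union of the irreducible components of $B_t$ of dimension at least $p$}\,.\]
If $T$ is a positive closed current of bidimension $(p,p)$, then (C1) gives a finite decomposition into positive closed currents,
\begin{equation}\label{e:dec}
T=\sum_{r\geq1}T_r\,,\qquad T_r:=\one_{B_{r-1}\setminus B_r}T\,,\qquad\|T\|=\sum_{r\geq1}\|T_r\|\,.
\end{equation}
The next two propositions estimate the Hilbert function off $Y_t$ and on $Y_t$.

\begin{Proposition}\label{P:an}
If $Z\subset E_1(T)$, then for all $s,t\geq0$,
\[h_{Z\setminus Y_t}(s)\leq(s+1)^{p-1}\sum_{r=1}^t\min\{r,s+1\}\,\|T_r\|\,.\]
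\end{Proposition}

\begin{proof}
We may assume that $Z\not\subset Y_t$. By (C1) we have $\sum_{r>t}T_r=\one_{B_t}T=\one_{Y_t}T$, and this current is supported on $Y_t$. Hence
\[1\leq\nu(T,x)=\sum_{r=1}^t\nu(T_r,x)\quad\text{for }x\in Z\setminus Y_t\,.\]
Choose $A\subset Z\setminus Y_t$ with $|A|=h_A(s)=h_{Z\setminus Y_t}(s)$, and sum this inequality over $A$. If $T_r\neq0$ then $I_r\neq0$, and $T_r$ has no mass on $B_r$. So Lemma \ref{L:an} applies to $T_r$, with $f_1,\ldots,f_l$ a basis of $I_r$, and the estimate follows.
\end{proof}

\begin{Proposition}\label{P:alg}
For $0\leq s\leq t$ we have
\[h_{Y_t}(s)\leq\binom{s+p}{p}\,\rho(s,t)\,,\quad\text{where }\ \rho(s,t):=\#\{\beta\in\Delta:\,|\beta|\leq s,\ d(\beta)>t\}\,.\]
\end{Proposition}

\begin{proof}
We may assume that $Y_t\neq\emptyset$. Take a finite subset of $Y_t$ with the same Hilbert function as $Y_t$ in degree $s$. Through each of its points choose a $p$-dimensional subvariety of $Y_t$. Their union is a $p$-variety $Y\subset B_t$ with $h_Y(s)=h_{Y_t}(s)$.

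Choose generic coordinates such that $Y$ misses $\{w_0=\ldots=w_p=0\}$. Then no component of $Y$ lies in $\{w_0=0\}$. Let $Y^0$ be the part of $Y$ in the chart $w_0=1$, with coordinates $(z,w')$, $w'=(w_1,\ldots,w_p)$. We have $|z|\leq C(1+|w'|)$ on $Y^0$, and the projection $w':Y^0\to\CC^p$ is a branched covering, say with $D$ sheets. Denote by $\Gamma_c$ its fiber over $c\in\CC^p$, and by $\mathcal P_s$ the space of polynomials of degree at most $s$ in $(z,w')$. We divide the rest of the proof in two steps.

\smallskip

{\em Step 1. For $c$ outside a proper algebraic subset of $\CC^p$, the restriction of $\mathcal P_s$ to $\Gamma_c$ has dimension at most $\rho(s,t)$.}

The coordinates obtained by replacing $w_i$ with $w_i-c_iw_0$, $1\leq i\leq p$, are generic for $c$ in a Zariski open set containing $0$. So it is enough to treat $c=0$.

Let $\beta\in\NN^q$ satisfy $d(\beta)\leq t$. There is a form $P\in I$ of degree $d(\beta)$ with initial monomial $z^\beta w_0^i$, and $P$ vanishes on $B_t\supset Y$. By the definition of the order, any other monomial $z^{\beta'}w_0^{i'}$ of $P$ has either $|\beta'|<|\beta|$, or $|\beta'|=|\beta|$ and $z^{\beta'}<z^\beta$. Setting $w_0=1$ and $w'=0$, we see that on $\Gamma_0$ the function $z^\beta$ is a linear combination of smaller monomials in $z$. By induction, the restriction of $\mathcal P_s$ to $\Gamma_0$ is spanned by the $z^\beta$ with $|\beta|\leq s$ and $d(\beta)>t$. These $\beta$ lie in $\Delta$, because $t\geq s$.

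\smallskip

{\em Step 2.} Over a small ball $U\subset\CC^p$ that avoids the branch locus, the covering has $D$ holomorphic sections $\sigma_1,\ldots,\sigma_D$. For $c\in U$ consider the vector space
\[\mathcal E(c)=\{(P(\sigma_1(c)),\ldots,P(\sigma_D(c))):\,P\in\mathcal P_s\}\subset\CC^D\,.\]
After shrinking $U$ and relabeling, we may assume that $\mathcal E(c)$ has constant dimension $r$ and projects isomorphically onto the first $r$ coordinates. By Step 1, $r\leq\rho(s,t)$. There are then holomorphic functions $\varphi_{li}$ on $U$ such that
\begin{equation}\label{e:sheets}
P\circ\sigma_l=\sum_{i=1}^r\varphi_{li}\,(P\circ\sigma_i)\quad\text{for all }P\in\mathcal P_s,\ 1\leq l\leq D\,.
\end{equation}

Fix $c\in U$, and suppose that $P\circ\sigma_1,\ldots,P\circ\sigma_r$ vanish to order at least $s+1$ at $c$. This amounts to $r\binom{s+p}{p}$ linear conditions on $P\in\mathcal P_s$. By \eqref{e:sheets}, all the $P\circ\sigma_l$ vanish to order at least $s+1$ at $c$. The $l$-th elementary symmetric function of the values of $P$ on the fibers extends to an entire function on $\CC^p$ which is $O((1+|w'|)^{ls})$. It is therefore a polynomial of degree at most $ls$. It vanishes to order at least $l(s+1)$ at $c$, so it is zero. As this holds for $1\leq l\leq D$, we get $P=0$ on $Y^0$. Since $Y^0$ is dense in $Y$, it follows that $h_Y(s)\leq r\binom{s+p}{p}$.
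\end{proof}

\section{Proofs of the main results}\label{S:proofs}

We first construct a variety of degree at most $q!\,\mu_p(Z)$ through $Z$. The last assertion of the following proposition is needed only in Section \ref{S:multi}.

\begin{Proposition}\label{P:cone}
Every nonempty finite set $Z\subset\PP^n$ lies on a $p$-variety $W$ with $\deg W\leq q!\,\mu_p(Z)$. If $I_Z$ is generated by forms that are invariant under a group $\Gamma\subset GL_{n+1}(\CC)$, then $W$ can be chosen $\Gamma$-invariant.
\end{Proposition}

\begin{proof}
Let $w_0,\ldots,w_p$ be generic linear forms, and let $\Lambda\subset\CC^{n+1}$ be the $q$-dimensional subspace where they vanish. The local ring $\mathcal O=\mathcal O_{\Lambda,0}$ is regular of dimension $q$, and the ideal $J=I_Z\mathcal O$ has colength $\mu_p(Z)$. Fix finitely many generators of $I_Z$, and let $F_1,\ldots,F_q$ be general linear combinations of them with complex coefficients. These polynomials need not be homogeneous.

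By the theorem of Northcott and Rees, $(F_1,\ldots,F_q)\mathcal O$ is a reduction of $J$. Its colength therefore equals the Hilbert--Samuel multiplicity $e(J)$; see \cite[Theorems 14.13, 14.14, 17.11]{Ma86}. Lech's inequality \cite{Le60} states that $e(J)\leq q!\,\dim\mathcal O/J$. Hence
\[\dim\mathcal O/(F_1,\ldots,F_q)\leq q!\,\mu_p(Z)\,.\]

Let $V$ be the germ at $0\in\CC^{n+1}$ of the set $\{F_1=\ldots=F_q=0\}$. It is defined by $q$ equations and meets $\Lambda$ only at $0$, so it has pure dimension $p+1$. Its multiplicity is at most the colength of the parameter ideal $(w_0,\ldots,w_p)$ in $\mathcal O_{V,0}$, hence at most $q!\,\mu_p(Z)$. Let $W\subset\PP^n$ be the projectivized tangent cone of $V$, with its reduced structure. It is the support of the exceptional divisor of the blow-up of $V$ at $0$. Thus $W$ is a $p$-variety and $\deg W\leq\mult_0V$. The $F_i$ vanish on the lines through $0$ that correspond to the points of $Z$, so $Z\subset W$. If the chosen generators are $\Gamma$-invariant, then so are the $F_i$, $V$ and $W$.
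\end{proof}

\begin{proof}[Proof of Theorem \ref{T:three}]
The first inequality follows by taking $T=[W]$, and the second one is Proposition \ref{P:cone}. The last one holds because $q\leq n+1$ and $13+5\log n\leq5n+8\leq(n+2)(n+3)$. It remains to prove that if $Z\subset E_1(T)$ then
\begin{equation}\label{e:goal}
\mu_p(Z)\leq(13+5\log n)\,\frac{n!}{(q-1)!}\,\|T\|\,.
\end{equation}

Set $K=64n^2$ and $H=1+\frac12+\ldots+\frac1K$. Since $\log K\leq H\leq1+\log K$, we have
\begin{equation}\label{e:H}
4+2\log n\leq H\leq5.2+2\log n\,.
\end{equation}
Splitting into blocks of $m$ consecutive integers shows that, for every integer $m\geq1$,
\begin{equation}\label{e:blocks}
\sum_{m<j\leq Km}\frac1j\geq H-1\,,\qquad\sum_{m\leq j<Km}\frac1j\leq H\,.
\end{equation}
For integers $0\leq b<j$ put
\[\theta(b,j):=\binom{j-1-b+p}{p}\Big/\binom{j-1+p}{p}=\prod_{i=0}^{p-1}\frac{j-b+i}{j+i}\,.\]
Then $(1-b/j)^p\leq\theta(b,j)\leq1$, so
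\begin{equation}\label{e:theta}
0\leq1-\theta(b,j)\leq\min\{1,pb/j\}\,.
\end{equation}
For $\beta\in\Delta$, with $b=|\beta|$ and $d=d(\beta)$, define
\[G(\beta):=\sum_{b<j\leq d}\frac{\theta(b,j)}{j}-\sum_{b<j\leq d/K}\frac1j\,,\qquad g(\beta):=\sum_{\substack{b<j\leq d\\ j<K(b+1)}}\frac{\theta(b,j)}{j}\,.\]
We bound $\sum G$ from above, compare $G$ with $g$, and bound $\sum g$ from below.

\medskip

{\em Step 1. We have $\sum_{\beta\in\Delta}G(\beta)\leq p!\,(H+1)\|T\|$.}

Fix $j\geq1$, and let $s=j-1$, $t=Kj-1$. We apply Lemma \ref{L:count} $(i)$ and Propositions \ref{P:an} and \ref{P:alg} to the three terms of the inequality
\[h_Z(s)\leq h_{Y_t}(s)+h_{Z\setminus Y_t}(s)\,.\]
Dividing by $\binom{s+p}{p}\geq j^p/p!$ we obtain
\[\sum_{\beta:\;|\beta|<j\leq d(\beta)}\theta(|\beta|,j)-\#\{\beta:\,|\beta|<j\leq d(\beta)/K\}\leq\frac{p!}{j}\sum_{r<Kj}\min\{r,j\}\,\|T_r\|\,,\]
where $\beta$ runs over $\Delta$. Now divide by $j$ and sum over $j\geq1$. The left side vanishes for large $j$, and we get
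\[\sum_{\beta\in\Delta}G(\beta)\leq p!\sum_{r\geq1}\|T_r\|\sum_{j>r/K}\frac{\min\{r,j\}}{j^2}\,.\]
By \eqref{e:blocks} with $m=\lfloor r/K\rfloor+1$, the inner sum is
\[\sum_{r/K<j\leq r}\frac1j+r\sum_{j>r}\frac1{j^2}\leq H+1\,.\]
The claim follows from \eqref{e:dec}.

\medskip

{\em Step 2. We have $G(\beta)\geq g(\beta)/2$ for all $\beta\in\Delta$.}

If $d<K(b+1)$, then $G(\beta)=g(\beta)\geq0$. Assume that $d\geq K(b+1)$. Then
\[G(\beta)=\sum_{d/K<j\leq d}\frac1j-\sum_{b<j\leq d}\frac{1-\theta(b,j)}{j}\,.\]
The first sum is at least $H-1$, by \eqref{e:blocks} with $m=\lfloor d/K\rfloor$. The second one is zero if $b=0$. If $b\geq1$, then by \eqref{e:theta} it is at most
\[\sum_{b<j\leq pb}\frac1j+pb\sum_{j>pb}\frac1{j^2}\leq\log p+1\,.\]
Using \eqref{e:H} we get $G(\beta)\geq H-2-\log p\geq H/2$. On the other hand $g(\beta)\leq H$, by \eqref{e:blocks} with $m=b+1$.

\medskip

{\em Step 3. We have $\sum_{\beta\in\Delta}g(\beta)\geq\left(1-\frac nK\right)\frac{p!\,(q-1)!}{n!}\,\mu_p(Z)$.}

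For $j\geq1$ write $s=j-1$ and $m=\lfloor j/K\rfloor$, so that $m\leq s$. The condition $j<K(b+1)$ is equivalent to $b\geq m$. Hence
\[\sum_{\beta\in\Delta}g(\beta)=\sum_{j\geq1}\Sigma_j\,,\qquad\Sigma_j:=\frac1j\sum_{b=m}^s\theta(b,j)\,N(b,s)\,.\]
By Lemma \ref{L:count} $(ii)$,
\[\Sigma_j\geq\frac{N(s,s)}{j\binom{s+p}{p}\binom{s+q-1}{q-1}}\;\sum_{b=m}^s\binom{s-b+p}{p}\binom{b+q-1}{q-1}\,.\]
The last sum counts the monomials of degree $s$ in $R$ whose degree in $z$ is at least $m$. These include the multiples of $z_1^m$, so the sum is at least
\[\binom{s-m+n}{n}\geq\Big(1-\frac mj\Big)^n\binom{s+n}{n}\geq\Big(1-\frac nK\Big)\binom{s+n}{n}\,.\]
Moreover, since $n=p+1+(q-1)$,
\[n!\binom{s+n}{n}=\prod_{i=0}^{n-1}(j+i)\geq\prod_{i=0}^{p-1}(j+i)\cdot j\cdot\prod_{i=0}^{q-2}(j+i)=p!\,(q-1)!\;j\binom{s+p}{p}\binom{s+q-1}{q-1}\,.\]
It follows that $\Sigma_j\geq\left(1-\frac nK\right)\frac{p!\,(q-1)!}{n!}\,N(s,s)$. Summing over $j$ and using \eqref{e:mu} completes Step 3.

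\medskip

The three steps give
\[\mu_p(Z)\leq\frac{2(H+1)}{1-n/K}\;\frac{n!}{(q-1)!}\,\|T\|\,.\]
Since $n/K\leq1/128$, \eqref{e:H} shows that the first factor is at most $13+5\log n$. This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If $Z\subset E_\alpha(T)$ is finite and nonempty, then $m_p(Z)\leq\|T\|/\alpha$. So $\delta_p(Z)\leq(n+3)!\,\|T\|/\alpha$ by Theorem \ref{T:three}, and Lemma \ref{L:finite} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:cons}]
$(i)$ Apply Theorem \ref{T:main} to $T=[V]$ and $\alpha=m$.

$(ii)$ Let $\mathcal K\subset\mathbb R^Z$ be the convex hull of the vectors $(\mult_xV/\deg V)_{x\in Z}$, where $V$ runs over the nonempty $p$-varieties. Each element of $\mathcal K$ is the vector of Lelong numbers on $Z$ of a current of mass $1$. So $\mathcal K$ is disjoint from the open convex set $\{t:\,t_x>1/m_p(Z)\text{ for all }x\}$. A separating hyperplane yields numbers $\lambda_x\geq0$, not all zero, such that $\sum\lambda_xt_x\leq\sum\lambda_x/m_p(Z)$ for all $t\in\mathcal K$. Normalize them so that $\sum\lambda_x=m_p(Z)$, and apply Theorem \ref{T:three}.

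$(iii)$ A generic linear projection gives a finite map $\pi:M\to\PP^n$ of degree $L^n$ with $\pi^\star\mathcal O(1)=L$. We have $\|\pi_\star T\|=\int_MT\wedge c_1(L)^p$, and $\pi(E_\alpha(T))\subset E_\alpha(\pi_\star T)$ by (C3). Let $W'$ be the $p$-variety provided by Theorem \ref{T:main} for $\pi_\star T$. Since $\pi$ is finite and flat, $W=\pi^{-1}(W')$ is a $p$-variety with $L^p\cdot W\leq L^n\deg W'$.
\end{proof}

We end this section with examples which show that the order of growth in our estimates is optimal.

\begin{Example}\label{E:star}
Take $N>n$ hyperplanes in general position in $\PP^n$, and let $Z$ be the set of the $\binom Nn$ points that lie on $n$ of them. For $x\in Z$, the union of the $N-n$ hyperplanes that miss $x$ contains $Z\setminus\{x\}$. Thus $h_Z(N-n)=\binom Nn=\dim R_{N-n}$, so $I_Z$ contains no nonzero form of degree at most $N-n$. It follows that $\mu_p(Z)\geq\binom{N-p}{q}$. The hyperplanes intersect $q$ at a time in $\binom Nq$ planes of dimension $p$, and each point of $Z$ lies on $\binom nq$ of these planes. Hence $m_p(Z)\leq\binom Nq/\binom nq$. Letting $N\to\infty$ we see that the constant in \eqref{e:goal} cannot be smaller than $\binom np$.
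\end{Example}

\begin{Example}\label{E:linear}
Let $H_1,\ldots,H_N$ be hyperplanes in general position in a subspace $\PP^{p+1}\subset\PP^n$, where $N>p+1$, and let $T=\frac1{p+1}\sum_i[H_i]$. Then $\|T\|=N/(p+1)$ and $E_1(T)$ consists of $\binom N{p+1}$ points. A generic projection onto $\PP^{p+1}$ maps any $p$-variety $W\supset E_1(T)$ to a hypersurface through $E_1(T)$ of degree at most $\deg W$. By Example \ref{E:star},
\[\deg W\geq N-p=(p+1)\|T\|-p\,.\]
So the linear dependence on $\|T\|/\alpha$ in Theorem \ref{T:main} is optimal, even when $E_\alpha(T)$ is finite, and the constant must be at least $p+1$.
\end{Example}

\begin{Remark}
Two questions remain open. First, for $p<n-1$ we do not know the best constant in Theorem \ref{T:main}, or whether it has to depend on $n$. Second, one may ask for multiplicities. If $\|T\|\geq1$ and $W_l\supset E_{2^l}(T)$ is given by Theorem \ref{T:main}, then the cycle $\sum_{2^l\leq\|T\|}2^lW_l$ has multiplicity at least $\lfloor\nu(T,x)\rfloor$ at every point $x$. Its degree is at most $(n+3)!\,\|T\|(1+\log_2\|T\|)$. For $p<n-1$ we do not know whether the logarithm can be removed.
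\end{Remark}

\section{Currents on multiprojective spaces}\label{S:multi}

Corollary \ref{C:cons} $(iii)$ applies to the manifold $X$ in \eqref{e:X}, but it gives a constant that depends on the K\"ahler class. To remove this dependence we pull the current back by a monomial map which turns the given class into one comparable with the hyperplane class of $\PP^n$. We will use the following standard comparison.

\begin{Lemma}\label{L:comp}
Let $S$ be a positive closed current of bidimension $(p,p)$ on $\CC^n$, and let $u,v$ be continuous psh exhaustion functions on $\CC^n$ with $v\leq u+O(1)$. Then
\[\int_{\CC^n}S\wedge(dd^cv)^p\leq\int_{\CC^n}S\wedge(dd^cu)^p\,.\]
\end{Lemma}

\begin{proof}
Fix a ball $U$ and $\varepsilon>0$. For large $C$, the function $\psi=\max\{v,(1+\varepsilon)u-C\}$ equals $v$ on $U$. It equals $(1+\varepsilon)u-C$ outside a compact subset of some larger ball $U'$. By Stokes' theorem,
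\[\int_US\wedge(dd^cv)^p\leq\int_{U'}S\wedge(dd^c\psi)^p=(1+\varepsilon)^p\int_{U'}S\wedge(dd^cu)^p\,.\]
Now let $\varepsilon\to0$ and let $U$ exhaust $\CC^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:multi}]
$(i)$ Replacing $T$ by $T/\alpha$ we may assume that $\alpha=1$. By Lemma \ref{L:finite} it is enough to cover a nonempty finite set $Z\subset E_1(T)$, and to do so for rational $a$. Indeed, for every $\varepsilon>0$ there is a rational $a'$ with $\omega_a\leq\omega_{a'}\leq(1+\varepsilon)\omega_a$. The statement is invariant under scaling $a$, so we may assume that $a_j=1/e_j$ with positive integers $e_j$.

After a unitary change of coordinates in each factor, $Z$ lies in the torus
\[\mathbb T=(\CC^\star)^n\subset\CC^n=\CC^{n_1}\times\ldots\times\CC^{n_k}\subset X\,.\]
Write $\zeta=(\zeta^1,\ldots,\zeta^k)$ for the coordinates on this chart, where $\zeta^j=(\zeta^j_1,\ldots,\zeta^j_{n_j})$. Take a second copy of $\CC^n$, with coordinates $\xi^j_i$, and regard it as a chart of $\PP^n$. Define
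\[f:\CC^n\to\CC^n\,,\qquad f(\xi)=\zeta\,,\quad\zeta^j_i=(\xi^j_i)^{e_j}\,.\]
Over $\mathbb T$ this is an unramified Galois covering. Its group $\Gamma$ multiplies each $\xi^j_i$ by an $e_j$-th root of unity. Consider the continuous psh exhaustion functions
\[u(\zeta)=\sum_{j=1}^k\frac1{2e_j}\log(1+|\zeta^j|^2)\,,\qquad v(\zeta)=\frac12\log\Big(1+\sum_{j,i}|\zeta^j_i|^{2/e_j}\Big)\,.\]
We have $dd^cu=\omega_a$ on $\CC^n$. The function $v$ is smooth on $\mathbb T$, and $v\circ f=\frac12\log(1+|\xi|^2)$ is a potential of the Fubini--Study form $\omega$ of $\PP^n$. Up to bounded terms, $u$ is the sum and $v$ is the maximum of the $k$ functions $e_j^{-1}\log^+|\zeta^j|$. Hence
\begin{equation}\label{e:uv}
v\leq u+O(1)\,,\qquad u\leq kv+O(1)\,.
\end{equation}

Let $T'=f^\star(T|_{\mathbb T})$. By Lemma \ref{L:comp} and \eqref{e:uv},
\begin{equation}\label{e:massT}
\int_{\mathbb T}T'\wedge\omega^p=|\Gamma|\int_{\mathbb T}T\wedge(dd^cv)^p\leq|\Gamma|\int_XT\wedge\omega_a^p\,.
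\end{equation}
By (C1), $T'$ extends by zero to a positive closed current on $\PP^n$. By (C3), the finite set $Z'=f^{-1}(Z)$ is contained in $E_1(T')$.

Let $\Gamma$ act on $\CC^{n+1}$ by fixing the homogenizing coordinate. The ideal $I_{Z'}$ is stable under $\Gamma$, so it is spanned by homogeneous eigenvectors. Each of them is the product of an invariant form and a monomial in the $\xi^j_i$. The monomial has no zero on $Z'$, so the invariant form belongs to $I_{Z'}$. Thus $I_{Z'}$ is generated by invariant forms. Proposition \ref{P:cone} and Theorem \ref{T:three} yield a $\Gamma$-invariant $p$-variety $W'\subset\PP^n$ with
\begin{equation}\label{e:degW}
Z'\subset W'\,,\qquad\deg W'\leq q!\,\mu_p(Z')\leq(n+3)!\,\|T'\|\,.
\end{equation}

Let $W$ be the closure of $f(W'\cap\mathbb T)$ in $X$. It is a $p$-variety containing $Z$. By invariance, $W'\cap\mathbb T=f^{-1}(W\cap\mathbb T)$. We apply Lemma \ref{L:comp} to the current $[W']$ and the functions $u\circ f\leq k\,v\circ f+O(1)$, and obtain
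\[|\Gamma|\int_W\omega_a^p=\int_{W'\cap\mathbb T}\big(dd^c(u\circ f)\big)^p\leq k^p\int_{W'\cap\CC^n}\omega^p\leq k^p\deg W'\,.\]
Together with \eqref{e:massT} and \eqref{e:degW}, this gives $\int_W\omega_a^p\leq k^p(n+3)!\int_XT\wedge\omega_a^p$.

\smallskip

$(ii)$ Let $c_j=\int_XT\wedge\omega_j$ and $\varepsilon>0$. We apply $(i)$ with $a_j=1/(c_j+\varepsilon)$. Since $\int_XT\wedge\omega_a\leq k$, we get a curve $W\supset E_\alpha(T)$ with
\[\int_W\omega_j\leq\frac{k^2(n+3)!}{\alpha}\,(c_j+\varepsilon)\,,\quad1\leq j\leq k\,.\]
The left sides are integers, so for sufficiently small $\varepsilon$ these inequalities also hold with $c_j$ in place of $c_j+\varepsilon$.
\end{proof}

\begin{thebibliography}{XXXX}

\bibitem[B70]{B70} E. Bombieri, {\em Algebraic values of meromorphic maps}, Invent. Math. {\bf 10} (1970), 267--287; addendum, ibid. {\bf 11} (1970), 163--166.

\bibitem[Ch89]{Ch89} M. Chardin, {\em Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France {\bf 117} (1989), 305--318.

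\bibitem[CP99]{CP99} M. Chardin and P. Philippon, {\em R\'egularit\'e et interpolation}, J. Algebraic Geom. {\bf 8} (1999), 471--481; erratum, ibid. {\bf 11} (2002), 599--600.

\bibitem[Chi89]{Chi89} E. M. Chirka, {\em Complex analytic sets}, Kluwer, Dordrecht, 1989.

\bibitem[C06]{C06} D. Coman, {\em Entire pluricomplex Green functions and Lelong numbers of projective currents}, Proc. Amer. Math. Soc. {\bf 134} (2006), 1927--1935.

\bibitem[CG09]{CG09} D. Coman and V. Guedj, {\em Quasiplurisubharmonic Green functions}, J. Math. Pures Appl. {\bf 92} (2009), 456--475.

\bibitem[CH19]{CH20} D. Coman and J. Heffers, {\em Lelong numbers of bidegree $(1,1)$ currents on multiprojective spaces}, arXiv:1901.11157.

\bibitem[CT15]{CT15} D. Coman and T. T. Truong, {\em Geometric properties of upper level sets of Lelong numbers on projective spaces}, Math. Ann. {\bf 361} (2015), 981--994; arXiv:1305.0864.

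\bibitem[D92]{D92} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. {\bf 1} (1992), 361--409.

\bibitem[D93]{D93} J.-P. Demailly, {\em Monge--Amp\`ere operators, Lelong numbers and intersection theory}, in: Complex analysis and geometry, Plenum, New York, 1993, 115--193.

\bibitem[D12]{Dbook} J.-P. Demailly, {\em Complex analytic and differential geometry}, online book, 2012.

\bibitem[DV23]{DV23} Do Duc Thai and D.-V. Vu, {\em Volume of components of Lelong upper-level sets}, arXiv:2301.05960.

\bibitem[E95]{Ei95} D. Eisenbud, {\em Commutative algebra with a view toward algebraic geometry}, Grad. Texts in Math. 150, Springer, New York, 1995.

\bibitem[G98]{Gr98} M. Green, {\em Generic initial ideals}, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, Basel, 1998, 119--186.

\bibitem[HS26]{HS26} T. H. H\`a and A. Sivakumar, {\em Polynomial interpolation and the Waldschmidt constant of points in projective space}, arXiv:2608.16040.

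\bibitem[He19]{He19} J. Heffers, {\em On Lelong numbers of positive closed currents on $\PP^n$}, Complex Var. Elliptic Equ. {\bf 64} (2019), 352--360.

\bibitem[KY26]{KY26} A. U. \"O. Ki\c{s}isel and O. Yaz{\i}c{\i}, {\em Lelong numbers above an arbitrary bound and plane curves}, arXiv:2611.24365.

\bibitem[L60]{Le60} C. Lech, {\em Note on multiplicities of ideals}, Ark. Mat. {\bf 4} (1960), 63--86.

\bibitem[Ma86]{Ma86} H. Matsumura, {\em Commutative ring theory}, Cambridge University Press, Cambridge, 1986.

\bibitem[Me98]{Me98} M. M\'eo, {\em In\'egalit\'es d'auto-intersection pour les courants positifs ferm\'es d\'efinis dans les vari\'et\'es projectives}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 26} (1998), 161--184.

\bibitem[Si74]{Siu74} Y.-T. Siu, {\em Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. {\bf 27} (1974), 53--156.

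\bibitem[Sk77]{Sk77} H. Skoda, {\em Estimations $L^2$ pour l'op\'erateur $\overline\partial$ et applications arithm\'etiques}, in: S\'eminaire Pierre Lelong (Analyse) 1975/76, Lecture Notes in Math. 578, Springer, Berlin, 1977, 314--323.

\bibitem[Wa77]{Wa77} M. Waldschmidt, {\em Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables II}, in: S\'eminaire Pierre Lelong (Analyse) 1975/76, Lecture Notes in Math. 578, Springer, Berlin, 1977, 108--135.

\bibitem[W20]{W20} M. N. Walsh, {\em The polynomial method over varieties}, Invent. Math. {\bf 222} (2020), 469--512.

\end{thebibliography}

\end{document}
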